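\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\PH{{\cal PH}}
\def\mm{{\cal M}}
\def\cc{{\cal C}}
\def\ep{\epsilon}
\def\loc{{\rm loc}}
\def\dist{{\rm dist}}
\def\osc{{\rm osc}}
\def\la{\langle}
\def\ra{\rangle}
\def\endofproof{{\rule{6pt}{6pt}}}
\newcommand{\st}[2]{\bigskip\noindent{\bf #1.} {\it #2}\bigskip}
\newcommand{\pf}[1]{\noindent{\it Proof of #1.}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\large\bf Exponential mixing for generic partially hyperbolic diffeomorphisms with one-dimensional center}

\bigskip

{\footnotesize\noindent
{\bf Abstract.} We prove that an open and dense set of $C^\infty$ volume preserving partially hyperbolic diffeomorphisms with one-dimensional center have exponential decay of correlations. The manifold may have any dimension. Nothing is assumed about the regularity of holonomies, the pinching of expansion rates, the existence of a center foliation or the sign of the center exponent. In particular the result applies near the time-one map of any volume preserving Anosov flow. The cancellation comes from the roughness of the invariant bundles, which we show to be an open and dense property.}

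\section{Introduction}

\subsection{Introduction and main results}

Let $M$ be a closed connected $C^\infty$ manifold with a smooth probability volume $m$. Denote by $\PH$ the set of $C^\infty$ diffeomorphisms $f$ preserving $m$ which admit a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-zero bundles, with $\dim E^c=1$, and a Riemann metric such that
$$|Df\,v^s|<\min\{1,|Df\,v^c|\},\qquad |Df\,v^u|>\max\{1,|Df\,v^c|\}$$
for unit vectors $v^s,v^c,v^u$ of these bundles at the same point. We give $\PH$ the $C^\infty$ topology. It contains the time-one maps of volume preserving Anosov flows, the circle extensions of volume preserving Anosov diffeomorphisms, and all small volume preserving perturbations of these maps.

We call $f$ {\it exponentially mixing} if there are $\delta,c,C>0$ such that
\begin{equation}\label{mix}
\left|\int (u\circ f^n)\,v\,dm-\int u\,dm\int v\,dm\right|\le Ce^{-cn}\|u\|_{H^\delta}\|v\|_{H^\delta},\qquad n\ge0,
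\end{equation}
for all $u,v$ in the Sobolev space $H^\delta(M)$. By mollification this gives exponential decay for H\"older observables of every exponent. The main result is the following.

\st{Theorem 1.1}{The exponentially mixing diffeomorphisms contain an open and dense subset of $\PH$.}

The proof is based on a {\it roughness condition} for $f$.

\medskip\noindent
{\sc (R):} {\it For some integer $K$, no immersed $C^K$ curve in an unstable leaf carries a $C^K$ vector field which lies everywhere in $E^s\oplus E^u$ and nowhere in $E^u$.}

\st{Theorem 1.2}{If $f\in\PH$ is mixing and both $f$ and $f^{-1}$ satisfy {\rm (R)}, then $f$ is exponentially mixing.}

\noindent{\bf Theorem 1.3.} {\it The condition {\rm (R)} holds on an open and dense subset of $\PH$.}

\bigskip

Rodriguez Hertz, Rodriguez Hertz and Ures \cite{RRU} proved that accessibility holds on an open and dense subset of $\PH$. Every accessible element of $\PH$ has the Kolmogorov property and is therefore mixing (\cite{RRU}, \cite{BW}). Hence Theorem 1.1 follows from Theorems 1.2 and 1.3. Here are two consequences.

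\st{Corollary 1.4}{Let $\phi_t$ be a $C^\infty$ volume preserving Anosov flow on a closed connected manifold of any dimension. Among the $C^\infty$ volume preserving diffeomorphisms that are $C^1$ close to $\phi_1$, a $C^\infty$ open and dense set are exponentially mixing.}

\noindent{\bf Corollary 1.5.} {\it For $f$ in an open and dense subset of $\PH$ the system $(f,m)$ is Bernoulli. Moreover the transfer operator ${\cal L}u=u\circ f^{-1}$ acts on a Hilbert space ${\cal H}$, $H^\delta\subset{\cal H}\subset H^{-\delta}$, with norm less than $1$ on the elements of mean zero.}

\bigskip

The first statement of Corollary 1.5 follows from the theorem of Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKR} that exponentially mixing volume preserving $C^{1+\alpha}$ diffeomorphisms are Bernoulli. For the second take $e^{-c}<\rho<1$ and $\|u\|_{\cal H}^2=|\int u|^2+\sum_{n\ge0}\rho^{-2n}\|{\cal L}^n(u-\int u)\|^2_{H^{-\delta}}$.

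Exponential mixing in the presence of a neutral direction goes back to Dolgopyat \cite{D1}, who treated Anosov flows with $C^1$ jointly non-integrable foliations. The starting point of this paper is the extension of his estimates by Stoyanov \cite{St1} to Axiom A flows of any dimension. It requires a non-integrability condition, Lipschitz holonomies and a regular distortion of Bowen balls. The last two hypotheses reflect the main difficulty in higher dimensions, where the invariant bundles are only H\"older and the dynamics along them is far from conformal. Liverani \cite{L} and Stoyanov \cite{St2} overcame this difficulty for contact Anosov flows, and Butterley and War \cite{BuW} reduced the requirement to one $C^1$ foliation. In dimension three Tsujii \cite{T} proved exponential mixing for generic volume preserving Anosov flows, and Tsujii and Zhang \cite{TZ1} for all smooth mixing ones.

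All these proofs use the translations along the flow, which commute with the dynamics. This symmetry is destroyed when the time-one map is perturbed as a diffeomorphism, and rates of mixing for partially hyperbolic maps are a well-known open problem (see \cite{W} and the introduction of \cite{TZ2}). Results were available for special classes, such as maps with mostly contracting center \cite{D2} and compact group extensions \cite{D3}. The closest earlier work is the recent paper \cite{TZ2} of Tsujii and Zhang. They prove exponential mixing for volume preserving diffeomorphisms near the time-one map of a generic volume preserving Anosov flow in dimension three. Theorem 1.1 holds in all dimensions and does not require closeness to a flow.

We do not prove that every accessible element of $\PH$ is exponentially mixing. For instance (R) fails for the time-one map of a contact flow, so Corollary 1.4 covers most perturbations of that map but not all of them. Centers of higher dimension and measures other than $m$ are not treated.

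Section 2 fixes the notation. In section 3 we turn (R) into a quantitative estimate. Sections 4 and 5 contain the proof of Theorem 1.2, and section 6 that of Theorem 1.3.

\subsection{Comments on the proof of the main result}

Let $\Pi_s$ and $\Pi_u$ be averaging operators along local stable and unstable leaves. The central point is that $\Pi_u^*\Pi_s$ {\it gains a fraction of a derivative}. Since $u\circ f^n$ is almost constant along stable leaves and $v\circ f^{-n}$ is almost constant along unstable ones, this leads to the inequality $c_{2n}\le Cc_n^2+Ce^{-cn}$ for the correlations $c_n$. Any mixing is then exponential.

To prove the gain at a scale $h$, we group the local unstable leaves into thin cells defined by a stopping time. Within a cell the problem becomes an estimate for an oscillatory integral operator. Its phase $\Phi(x,y)$ is the gap, in the center direction, between the stable leaf through $x$ and the unstable leaf through $y$. This is the analogue of the temporal distance function of a flow. In each variable $\Phi$ is a {\it template}, i.e. the center component of a smooth vector field along a leaf. Templates were introduced in \cite{T} and developed in \cite{TZ1}, \cite{EPZ}. They are also our way of exploiting roughness.

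Either the rough part of $\Phi$ in $x$ is large, or its smooth part dominates. In the first case repeated differencing in $x$, in the manner of Weyl and Gowers \cite{G}, removes the smooth part and leaves a phase which is polynomial in $y$. In the second case we use non-stationary phase in $x$. Both cases require that templates and their differences are rarely small. No uniform control of distortion is available for this. However an argument in the style of Yomdin \cite{Y} gives control at most scales, and mean porosity (cf. \cite{KR}) shows that most scales suffice. Theorem 1.3 is proved by a random perturbation with a union bound over polynomial data, in the spirit of \cite{T}.

\section{Preliminaries}

Fix $f\in\PH$ and set $d=\dim M$, $d_s=\dim E^s$, $d_u=\dim E^u$. The letters $c,C$ denote positive constants that may change from line to line. A family of objects is {\it uniformly smooth} if the derivatives of each order are bounded over the family. We use the following standard facts (\cite{HPS}, \cite{BP}, \cite{PSW}) and their stable counterparts.

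\medskip
(H1) For some $\theta\in(0,1)$ the three bundles are $\theta$-H\"older. The local unstable leaves $W^u_\loc(z)$, called {\it plaques}, are uniformly smooth. The plaques through $z$ and $z'$ are $C\,d(z,z')^\theta$-close.

\smallskip
(H2) In a foliation box, $dm=\varrho\,dx\,d\mu$. Here $x$ is a coordinate along the plaques, $\varrho>0$ is $\theta$-H\"older, and $\mu$ is a measure on the set of plaques. The measure $\mu$ is comparable to the Lebesgue measure of any uniformly smooth and uniformly transverse disc.

\medskip\noindent
The bundles and plaques depend continuously on $f$. Bounds on $k$ derivatives are uniform on a $C^{k+2}$ neighbourhood of $f$.

Let $e^c$ be a unit vector in $E^c$, let $\alpha$ be the $1$-form with kernel $E^s\oplus E^u$ and $\alpha(e^c)=1$, and write $Df\,e^c=\lambda\,e^c$. These objects are defined up to sign. We always work near a single orbit, along which we choose the signs so that $\lambda>0$.

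Fix a finite atlas of charts $(x,y,t)\in\R^{d_u}\times\R^{d_s}\times\R$ in which $m$ is the Lebesgue measure and $E^u,E^s,E^c$ make small angles with the coordinate subspaces. Points and vectors are added in these charts. An unstable plaque is a graph over the $x$-space, and we use $x$ also for the corresponding point of the plaque. A section of $TM/E^u$ over the plaque is represented by a {\it vertical} vector field, i.e. one with zero $x$-component.

\st{Lemma 2.1}{For $x\in W^u_\loc(p)$ set $J(x)=\prod_{j\ge1}\lambda(f^{-j}x)/\lambda(f^{-j}p)$. The sections $e=Je^c$ of $TM/E^u$ are uniformly smooth along the plaques.}

\pf{Lemma 2.1} The line $(E^c\oplus E^u)/E^u$ is attracting for the projective action of $Df$ on $TM/E^u$, and $f^{-1}$ contracts the plaques. By the $C^r$ section theorem \cite{HPS} this line is uniformly smooth along plaques. Let $\hat e$ be its unit generator for the quotient metric and write $Df\,\hat e=\hat\lambda\,\hat e$. Then $\hat\lambda$ is uniformly smooth along plaques, so the product $\hat J(x)=\prod_{j\ge1}\hat\lambda(f^{-j}x)/\hat\lambda(f^{-j}p)$ converges with all derivatives. The functions $\hat\lambda$ and $\lambda$ differ by a continuous multiplicative coboundary, and therefore $e$ is a constant multiple of $\hat J\hat e$. \endofproof

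\bigskip

Write a section of $TM/E^u$ as $P=\sum v_i\partial_{y_i}+we$, or briefly $P=(v,w)$. Thus $v$ represents the class of $P$ modulo $E^c\oplus E^u$. The {\it template} of $P$ is the function
\begin{equation}\label{templ}
\psi_P=\alpha(P)/J=w+\Psi v ,
\end{equation}
where the row vector $\Psi$ is uniformly H\"older and depends continuously on $p$. The map $Df$ sends $e$ to a constant multiple of the corresponding section of the image plaque. After division by this constant it acts by
\begin{equation}\label{coc}
(v,w)\longmapsto(A_1v,\;w+A_2v)
\end{equation}
with $A_1,A_1^{-1},A_2$ uniformly smooth, and it leaves the template unchanged. A change of chart or of base point has the same form. The analogous objects over stable plaques, defined by means of $f^{-1}$, are denoted by $J',e',\psi'$.

Let (R$_K$) be the following statement: there is no curve $\gamma$ in an unstable plaque with a section $P$ along it, both of class $W^{K,\infty}$, such that $\gamma'\ne0$, $v\neq0$ and $\psi_P=0$ everywhere. Then (R) means that (R$_K$) holds for all large $K$.

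We will use three facts about polynomials $\pi$ of degree at most $D$ on the unit cube (see \cite{CW}). All constants in them depend on $D$.

\medskip
(P1) $\sup|\pi|$ is comparable to the supremum over any cube of comparable size and position, and it controls all derivatives of $\pi$.

(P2) The set where $|\pi|\le s\sup|\pi|$ has measure at most $Cs^{1/D}$.

(P3) If $\pi$ is real, then $|\int e^{i\pi}|\le C(\osc\,\pi)^{-1/D}$.

\section{Non-concentration of templates}

For a function $g$ on an interval $I$ set $[g]_{j,I}=|I|^j\sup_I|g^{(j)}|$. Fix $K\ge3$. For a curve $\gamma$ in an unstable plaque, written in the coordinate $x$, and a section $P=(v,w)$ along it set
$$\|\gamma\|_I=\max_{1\le j\le K}[\gamma]_{j,I},\qquad \rho_I(P)=\max_{0\le j\le K}[v]_{j,I}+[w]_{K,I}.$$
Notice that only the top derivative of $w$ enters. Given $\tau\in I$, let $(\gamma_j,P_j)$ be the $j$-th iterate of $(\gamma,P)$, written in the plaque of $f^j\gamma(\tau)$ and normalized as in (\ref{coc}). All $P_j$ have the same template.

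There are $\Lambda>1$, {\bf independent of $K$}, and $\ell_0=\ell_0(K)\le1$ such that $\|\gamma_j\|_I\le\ell_0$ implies
\begin{equation}\label{step}
\|\gamma_{j+1}\|_I\le\Lambda\|\gamma_j\|_I,\qquad \rho_I(P_{j+1})\le\Lambda\rho_I(P_j),\qquad |v_{j+1}|\ge|v_j|/\Lambda .
\end{equation}
Indeed, in the chain rule each term containing a higher derivative of $f$, or a derivative of $A_1$ or $A_2$, has an extra factor $\|\gamma_j\|_I$. We also have $|\gamma_j'|\ge ce^{cj}|\gamma'|$.

\st{Lemma 3.1}{There is $C_0$, independent of $K$, and there are $c_0>0$ and an integer $\Theta\ge2$, depending on $K$, with the following property. Let $I_0\supset\dots\supset I_N$ be intervals containing $\tau$ with $|I_i|=\Theta^{-i}|I_0|$, and assume that
$$\|\gamma\|_{I_0}\le\ell_0,\quad\rho_{I_0}(P)\le1,\quad |I_0||\gamma'(\tau)|\ge\Theta^{-N},\quad|v(\tau)|\ge\Theta^{-N}.$$
Then for all but $C_0N/K$ of the intervals $I=I_1,\dots,I_N$ there exists $j$ with
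\begin{equation}\label{reg}
\|\gamma_j\|_I\le\ell_0,\qquad \sup_I\,|I|\,|\gamma_j'|\,|v_j|\ge c_0\,\rho_I(P_j),\qquad\rho_I(P_j)\ge\Theta^{-C_0N}.
\end{equation}}

\pf{Lemma 3.1} Choose $C_*$ large in terms of $K$, and then $\Theta$ large. Let $j_i$ be the largest integer such that $\|\gamma_j\|_{I_i}\le\ell_0$ for all $j\le j_i$, and set $\rho_i=\rho_{I_i}(P_{j_i})$. The sequence $j_i$ is non-decreasing. The growth of $|\gamma'_j(\tau)|$ gives $j_N\le CN\log\Theta$ with $C$ independent of $K$. On $I_{i+1}$ we have
\begin{equation}\label{top}
[\gamma_{j_i}]_K\le\Theta^{-K},\qquad [v_{j_i}]_K+[w_{j_i}]_K\le\Theta^{-K}\rho_i .
\end{equation}

Suppose that $[\gamma_{j_i}]_{1,I_{i+1}}\le C_*\Theta^{-K}$. Interpolation with (\ref{top}) gives $\|\gamma_{j_i}\|_{I_{i+1}}\le\ell_0\Theta^{1-K}$, so $j_{i+1}-j_i\ge cK\log\Theta$ by (\ref{step}). This happens for at most $CN/K$ values of $i$.

Suppose that $[v_{j_i}]_{0,I_{i+1}}\le C_*\Theta^{-K}\rho_i$. In the same way we get $\rho_{i+1}\le\Theta^{1-K}\Lambda^{j_{i+1}-j_i}\rho_i$. Without the factor $\Theta^{1-K}$ this inequality holds for every $i$. Since $\rho_0\le\Lambda^{j_0}$ and $\rho_N\ge|v_{j_N}(\tau)|\ge\Lambda^{-j_N}\Theta^{-N}$, this case too happens for at most $CN/K$ values of $i$.

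For any other $i$ take $I=I_{i+1}$ and $j=j_i$. By (\ref{top}), each of $\gamma_j'$ and $v_j$ differs on $I$ from a polynomial of degree less than $K$ by at most $C/C_*$ times its supremum. By (P2) there is a point at which both are comparable to their suprema. Moreover $[\gamma_j]_{1,I}\ge\Theta^{-K}$, and $\rho_I(P_j)\le C[v_j]_{0,I}$ by interpolation. This gives the second inequality in (\ref{reg}). The third follows from $\rho_I(P_j)\ge|v_j(\tau)|\ge\Lambda^{-j_N}\Theta^{-N}$. \endofproof

\bigskip

Let ${\bf e}_1$ be the first basis vector of the $x$-space. For $\eta\in\R^k$ set
$$\Delta_\eta\psi(x)=\sum_{\nu\in\{0,1\}^k}(-1)^{|\nu|}\psi(x_\nu),\qquad x_\nu=x+(\nu\cdot\eta)\,{\bf e}_1 .$$
For $k=0$ this is just $\psi(x)$. It is essential that the exponent $A$ below does not depend on $k$ and $D$.

\st{Proposition 3.2}{Assume {\rm (R)}. There is $A$, depending only on $f$, with the following property. Given $k\ge0$, $D\ge1$ and a uniformly smooth family of sections over unstable plaques, there is $\beta>0$ such that the following holds for large $L$. If $P=(v,w)$ belongs to the family, $X$ is a cube of side $L^{-1}$ in the plaque and $\sup_X|v|\ge L^{-D}$, then
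$$|\Delta_\eta\psi_P(x)|\ge L^{-A}\sup_X|v|$$
for all $(x,\eta)\in X\times[-L^{-1},L^{-1}]^k$ outside a set of relative measure $L^{-\beta}$.}

\pf{Proposition 3.2} Choose $K\ge\max\{D+2,2^{k+1}C_0\}$ such that (R$_K$) holds. On the cube $X$ enlarged $2k+1$ times, $v$ is within $CL^{-D-2}$ of a polynomial of degree $D+1$. By (P1), $\rho_I(P)\le C\sup_X|v|$ for all segments $I$ in this cube. Divide $P$ by this bound. By (P2) we may discard the pairs $(x,\eta)$ with $|v(x_\nu)|<L^{-1}$ for some $\nu$.

Fix all coordinates of $x$ except the first, and consider $G(x_1,\eta)=\Delta_\eta\psi_P(x)$ on the resulting box in $\R^{k+1}$. Divide this box repeatedly into $\Theta^{k+1}$ equal boxes. Choose $N$ with $L^2\le\Theta^N<\Theta L^2$. The linear form $l_\nu=x_1+\nu\cdot\eta$ maps the nested boxes containing a given point onto nested intervals, to which Lemma 3.1 applies. So each point that was not discarded lies in at least $N/2$ boxes $B$ of generations $1,\dots,N$ such that all $2^k$ intervals $l_\nu(B)$ satisfy (\ref{reg}).

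Consider such a box $B$ and rescale it to unit size. Let $\rho$ be the largest of the $2^k$ numbers $\rho_I(P_j)$ in (\ref{reg}). On each interval $l_\nu(B)$ we have $\psi_P=w_j+\Psi(\gamma_j)v_j$, for the corresponding $j$. Subtracting Taylor polynomials from the functions $w_j$, we see that $G$ is the sum of a polynomial of degree less than $K$ and a function of $\theta$-H\"older norm at most $C\rho$. We claim that
\begin{equation}\label{low}
\sup_B|G|\ge c\rho .
\end{equation}
If not, divide by $\rho$ and take a limit along a sequence of counterexamples. We get continuous functions $\psi_\nu$ such that $\sum\pm\psi_\nu\circ l_\nu$ is a polynomial. For an index $\nu_0$ at which the maximum $\rho$ is attained, $\psi_{\nu_0}$ is the template of a $W^{K,\infty}$ section $(v,w)$ along a $W^{K,\infty}$ curve $\gamma$. By (\ref{reg}), both $\gamma'$ and $v$ are non-zero on some interval. The forms $l_\nu$ are pairwise non-proportional. For each $\nu\ne\nu_0$ differentiate, in the sense of distributions, in a direction that annihilates $l_\nu$ but not $l_{\nu_0}$. It follows that $\psi_{\nu_0}$ is a polynomial. Then $(v,w-\psi_{\nu_0})$ has zero template, contrary to (R$_K$). This proves (\ref{low}).

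By (\ref{low}) and (P1), the H\"older norm of $G$ on $B$ is at most $C\sup_B|G|$. Hence, for a fixed integer $b$, the box $B$ contains a box $b$ generations later on which $|G|\ge c\,\Theta^{-C_0N}$. With $A=2C_0+1$, that smaller box misses the exceptional set.

Thus every exceptional point that was not discarded lies in at least $N/(2b)$ boxes with such a hole whose generations are congruent modulo $b$. Each of these boxes loses the proportion $\Theta^{-b(k+1)}$ of its measure before the next generation in the same class. So the relative measure of these points is at most $b(1-\Theta^{-b(k+1)})^{N/(2b)}\le L^{-\beta}$. \endofproof

\st{Corollary 3.3}{In the same setting assume only that $\sup_X|P|\ge L^{-D}$. Then $|\psi_P|\ge L^{-A-3}\sup_X|P|$ outside a subset of $X$ of relative measure $L^{-\beta}$.}

\pf{Corollary 3.3} If $\sup_X|v|\ge L^{-2}\sup_X|P|$, use Proposition 3.2 with $k=0$. Otherwise apply (P2) to a Taylor polynomial of $w$. Outside a set of the required size $|w|\ge L^{-1}\sup_X|P|$, and this dominates $\Psi v$ in (\ref{templ}). \endofproof

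\section{The temporal distance function}

In this section and the next both $f$ and $f^{-1}$ satisfy (R), with a common constant $A$ in Proposition 3.2. Set $C_1=A+3$. Let $C_2>C_1$ be a large number depending only on $A$ and $\theta$, to be specified in the proof of Lemma 4.3. For $h>0$ set
$$L=h^{-\kappa},\qquad \ell=L^{C_2+1}h .$$
The letter $\ep$ denotes positive exponents depending only on $f$. {\bf We fix $\kappa>0$ so small that the powers of $L$ with exponents depending only on $f$ are negligible compared with $h^{-\ep}$.} Multiplicative constants and the exponents $\beta$ may depend on $\kappa$. Finally $h$ is small in terms of all these choices.

Fix an unstable plaque $\gamma$ and a cube $X$ of side $L^{-1}$ in the $x$-space. Let $p\in\gamma$ lie over the center of $X$, and set $\lambda_j=\lambda(f^{-1}p)\cdots\lambda(f^{-j}p)$. We consider only times $n\le C\log(1/h)$. For such times, products of a positive H\"older function along two orbits that stay $CL^{-1}$-close have ratio between $1/2$ and $2$.

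For nearby points $z,z'$ let $[z,z']$ be the small vector in $E^s(z)\oplus E^c(z)$ with $z+[z,z']\in W^u_\loc(z')$. Its length is comparable to $\dist(z,W^u_\loc(z'))$. Taylor's formula and transversality give
\begin{equation}\label{br}
[fz,fz']=Df\,[z,z']+O(|[z,z']|^2).
\end{equation}
For the norm $|v^s|+|v^c|$, the restriction of $Df$ to $E^s\oplus E^c$ has norm $\lambda$. Apply this to $f^{-1}$. If the orbits of $z$ and $z'$ stay $CL^{-1}$-close to that of $p$ from time $-n$ to time $0$, we get
\begin{equation}\label{back}
\lambda_n\,\dist\big(f^{-n}z,W^s_\loc(f^{-n}z')\big)\le C\lambda_j\,\dist\big(f^{-j}z,W^s_\loc(f^{-j}z')\big),\qquad0\le j\le n .
\end{equation}

Given $n$, set $q=f^{-n}p$. Let $Y$ be the cube of side $L^{-1}$ centered at $q$ in the stable plaque of $q$. For $x\in X$ write the stable plaque of $f^{-n}x$ as $y\mapsto y+Q_x(y)$, where $Q_x$ has zero $y$-component. Define
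$$a(x,y)=y+Q_x(y),\qquad z(x,y)=f^n(a(x,y)),\qquad \Phi(x,y)=-\lambda_n\,\psi'_{Q_x}(y),$$
$$\sigma_n=\sup_{X\times Y}|z(x,y)-x|,\qquad \omega_n=\lambda_n\sup_{X\times Y}|Q_x(y)| .$$
The sections $Q_x$ are uniformly smooth. So are the maps $y\mapsto z(x,y)$, because $f$ contracts stable plaques. {\bf Fix $D$ so large that $L^{-D}\le h^2\min\{1,\lambda_n^{-1}\}$} for all $n$ under consideration. On $X$ and $Y$, uniformly smooth maps are polynomials of degree less than $D$ up to $O(L^{-D})$.

\st{Lemma 4.1}{There is $n$ with $c\log(1/h)\le n\le C\log(1/h)$, where $c$ and $C$ depend only on $f$, such that $\sigma_n\le L^{C_1}h$ and $\omega_n\le L^{C_2}h$, and at least one of the following holds:
$$\mbox{\rm (I)}\quad\sigma_n\ge cL^{C_1}h,\qquad\qquad\mbox{\rm (II)}\quad\omega_n\ge cL^{C_2}h .$$
Moreover $\ell/\lambda_j\le h^\ep$ for $0\le j\le n$.}

\pf{Lemma 4.1} We first show that
\begin{equation}\label{size}
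\sigma_n+\omega_n\le C\lambda_je^{-cn},\qquad0\le j\le n .
\end{equation}
The points $a(x,y)$ and $f^{-n}x$ lie on one stable plaque. Their distance is multiplied by at most $Ce^{-c(n-j)}$ in the first $n-j$ steps. By domination it is multiplied by at most $C\lambda_je^{-cj}$ in the remaining ones. This proves the bound on $\sigma_n$.

By (\ref{back}), applied to $f^ny$ and $x$, and by (H1) we have $\omega_n\le C\lambda_je^{-c\theta j}$. This suffices for $j\ge\ep_0n$, for any fixed $\ep_0>0$. If $\ep_0$ is small, the remaining values of $j$ follow from the case $j=0$. For that case let $z'$ be the point of $W^u_\loc(f^ny)$ with the same $x$-coordinate as $x$. Then $d(z',x)\le Ce^{-c\theta n}$, so (\ref{back}) gives $\lambda_n\dist(f^{-n}z',W^s_\loc(f^{-n}x))\le Ce^{-c\theta n}$. Also $\lambda_nd(f^{-n}z',y)\le Ce^{-cn}$ by domination. This proves (\ref{size}).

Let $n$ be the first integer with $\sigma_n\le L^{C_1}h$ and $\omega_n\le L^{C_2}h$. Then $n\le C\log(1/h)$ by (\ref{size}), and $n\ge c\log(1/h)$ because $\sigma_n\ge cL^{-1}e^{-Cn}$. In particular $|Q_x|\le Ce^{-cn}$ is much smaller than $L^{-1}$. The images under $f$ of the stable cubes used for $n$ contain the cubes used for $n-1$, shrunk by a constant factor. Hence (P1) gives $\sigma_{n-1}\le C\sigma_n+Ch^2$ and $\omega_{n-1}\le C\omega_n+Ch^2$. By minimality of $n$, (I) or (II) holds. The last assertion now follows from (\ref{size}). \endofproof

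\bigskip

From now on $n=n(\gamma,X)$ is this integer. Identify the plaques near $\gamma$ with their points over the center of $X$, and give them the metric
$$d_n(p',p'')=\max\Big\{L\max_{0\le j\le n}d(f^{-j}p',f^{-j}p''),\ \ell^{-1}d(p',p'')\Big\}.$$

\st{Lemma 4.2}{There are distinct unstable plaques $\gamma_{y,t}$, for $y\in Y$ and $|t|\le\ell$, with $\gamma_{q,0}=\gamma$ and with the following properties.

{\rm (a)} For every $x\in X$ the plaque $\gamma_{y,t}$ contains a point of the form
$$z(x,y)+J(x)\,\big(t+\Phi(x,y)\big)\,e^c(x)+O(h^{1+\ep}).$$

{\rm (b)} In the coordinates $(y,t)$ the measure $\mu$ is comparable to a constant multiple of $dy\,dt$.

{\rm (c)} For fixed $r\in(0,1]$ let $\cc(r)$ be the set of plaques $\gamma_{y,t}$ with $y\in rY$ and $|t|\le r\ell$. Then $\cc(r)$ contains the $d_n$-ball of radius $r/C$ about $p$ and is contained in the ball of radius $Cr$.}

\pf{Lemma 4.2} (a) Set $b(y,t)=y+t\lambda_n^{-1}e'(y)$, and write $b=b(y,t)$, $a=a(x,y)$. Then $|b-a|\le C\ell/\lambda_n$. Define
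$$v_0=[a,b],\qquad b_i=f^ia+v_i,\qquad v_{i+1}=[f^{i+1}a,fb_i].$$
By (\ref{br}), Lemma 4.1 and induction, $|v_i|\le C\ell/\lambda_{n-i}\le Ch^\ep$, and $v_n=Df^nv_0+O(n\ell h^\ep)$. The stable part of $Df^nv_0$ is $O(\ell e^{-cn})$. For the center part, (H1) gives
$$\alpha(v_0)=\alpha_y(b-a)+O(h^\ep\ell/\lambda_n)=\lambda_n^{-1}J'(y)\big(t+\Phi(x,y)\big)+O(h^\ep\ell/\lambda_n).$$
Take $\ep_0>0$ small. For $i\le\ep_0n$ the point $f^ia$ is $e^{-cn}$-close to $f^iy$, since $|Q_x|\le Ce^{-cn}$. For $\ep_0n\le i\le n$ it is $e^{-cn}$-close to $f^{i-n}x$. As $J'(y)=\prod_{i\ge0}\lambda(f^iq)/\lambda(f^iy)$, it follows that
$$\prod_{i<n}\lambda(f^ia)=\lambda_n\,J(x)\,J'(y)^{-1}\,(1+O(h^\ep)).$$
So $b_n$ has the form stated in (a). The points $b_i$ stay $CL^{-1}$-close to the orbit of $q$, and $b_0\in W^u_\loc(b)$. By induction on $i$, the points $b_i$ obtained from different $x$ lie on one plaque. We call the last of these plaques $\gamma_{y,t}$.

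(b) The points $b(y,t)$ form a uniformly smooth disc transverse to $E^u$, with area element comparable to $dy\,dt/\lambda_n$. In particular distinct parameters give distinct plaques. The part of $\gamma_{y,t}$ over $X$ is mapped by $f^{-n}$ into $W^u_\loc(b(y,t))$. By bounded distortion the volume of the image is independent of $(y,t)$ up to a constant factor. Now use (H2) at times $0$ and $-n$ and the invariance of $m$.

(c) The second inclusion follows from (a) with $x=p$ and the bound on $v_i$, since $\sigma_n+\omega_n$ is much smaller than $\ell$. For the first let $d_n(p,p')\le r/C$. By (\ref{back}), $f^{-n}p'$ is within $C'r\ell/(C\lambda_n)$ of the stable plaque of $q$. If $C$ is large, its unstable plaque therefore contains a point $b(y,t)$ with $y\in rY$ and $|t|\le r\ell$. By induction $f^{i-n}p'$ lies on the plaque of $b_i$ for all $i\le n$. Hence $p'\in\gamma_{y,t}$. \endofproof

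\bigskip

Let $P_y=(v_y,w_y)$ be the vertical difference between the graphs $\gamma_{y,0}$ and $\gamma$. These sections are uniformly smooth and $P_q=0$. The vector $z(x,y)-x$ lies in $E^s(x)$ up to $O(h^{1+\ep})$. So Lemma 4.2(a) gives, for $x\in X$,
\begin{equation}\label{two}
\Phi(x,y)=w_y(x)+\Psi(x)v_y(x)+O(h^{1+\ep}),\qquad v_y(x)=\pi_x\big(z(x,y)-x\big)+O(h^{1+\ep}).
\end{equation}
Here $\pi_x$ is the linear map taking a vector at $x$ to its $v$-component. It is uniformly invertible on $E^s(x)$. Below $\E$ denotes the average over a cube.

\st{Lemma 4.3 (Main Lemma)}{There is $\beta>0$ such that for $L^{-1}\le h|\xi|\le L$ the operator
$$T_\xi g(y)=\E_{x\in X}\;e^{i\xi\Phi(x,y)}g(x)$$
from $L^2(X)$ to $L^2(Y)$, both with normalized measures, has norm at most $L^{-\beta}$.}

\pf{Lemma 4.3} Estimating $T_\xi T_\xi^*$ by its Hilbert--Schmidt norm gives
$$\|T_\xi\|^4\le\E_{y,y'}|S(y,y')|^2,\qquad S(y,y')=\E_x\,e^{i\xi(\Phi(x,y)-\Phi(x,y'))}.$$

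\noindent{\bf Case (I).} Take $k=D$. Applying the Cauchy--Schwarz inequality $k$ times in the variable $x_1$, and then averaging over $y$ and $y'$, we get
\begin{equation}\label{weyl}
\E_{y,y'}|S(y,y')|^{2^k}\le C\;\E_{x,\eta}\;{\bf 1}_{\{x_\nu\in X\text{ for all }\nu\}}\;\big|\E_y\,e^{i\xi\Delta_\eta\Phi(x,y)}\big|^2 ,
\end{equation}
where $\eta\in[-L^{-1},L^{-1}]^k$. Since $\Delta_\eta w_y=O(L^{-k})=O(h^2)$, (\ref{two}) gives
$$\Delta_\eta\Phi(x,y)=\sum_\nu(-1)^{|\nu|}\Psi(x_\nu)\,\pi_{x_\nu}\big(z(x_\nu,y)-x_\nu\big)+O(h^{1+\ep}).$$
For fixed $(x,\eta)$ the right-hand side is a polynomial in $y$ of degree less than $D$, up to $O(h^{1+\ep})$. At $y=q$ it is $O(h^{1+\ep})$.

By (I) and (\ref{two}) there is $y_*$ with $\sup_X|v_{y_*}|\ge cL^{C_1}h$. By Proposition 3.2, $|\Delta_\eta\Phi(x,y_*)|\ge cL^3h$ for all relevant $(x,\eta)$ outside a set of relative measure $L^{-\beta}$. For these $(x,\eta)$ the phase in (\ref{weyl}) has oscillation at least $L$. By (P3) the average over $y$ is then $O(L^{-1/D})$. This proves the lemma in case (I).

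\medskip
\noindent{\bf Case (II).} Choose $x_*$ with $\lambda_n\sup_Y|Q_{x_*}|\ge cL^{C_2}h$. Since $P_q=0$, (\ref{two}) gives $\Phi(x_*,q)=O(h^{1+\ep})$. So the template of $Q_{x_*}$ is negligible at $q$. It follows that $\sup_Y|Q_{x_*}-se'|\ge c\sup_Y|Q_{x_*}|$ for all real $s$: this is clear if $|s|$ is small compared with $\sup_Y|Q_{x_*}|$, and otherwise we evaluate the template at $q$. Apply Corollary 3.3 for $f^{-1}$ to these sections, with $s=\psi'_{Q_{x_*}}(y')$. For all pairs $(y,y')$ outside a set of relative measure $L^{-\beta}$ we get
$$|\Phi(x_*,y)-\Phi(x_*,y')|\ge cL^{C_2-A-3}h .$$
On the other hand $\Phi(p,\cdot)=0$, because $Q_p=0$.

Fix such a pair and rescale $X$ to the unit cube. By (\ref{two}) and (P1), the phase in $S(y,y')$ is $\pi+\chi+O(h^\ep)$. Here $\pi$ is a polynomial of degree less than $D$, coming from $w_y-w_{y'}$, and $\chi=\xi\Psi(v_y-v_{y'})$. For large $C_2$ we have
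$$\sup|\pi|\le CL^{C_2+1},\qquad\osc\,\pi\ge cL^{C_2-A-4},\qquad\|\chi\|_{C^\theta}\le CL^{C_1+1}.$$
By (P2), $|\nabla\pi|\ge L^{C_2-A-5}$ outside a set of measure $L^{-\beta}$. Divide the unit cube into cubes of side about $L^{A+6-C_2}$. On each of them $\pi$ is affine up to $O(L^{2A+13-C_2})$, and $\chi$ is constant up to $O(L^{C_1+1+\theta(A+6-C_2)})$. {\bf Fix $C_2$ so that both errors are $O(L^{-1})$.} On any of these cubes that contains a point with $|\nabla\pi|\ge L^{C_2-A-5}$, the average of $e^{i(\pi+\chi)}$ is then $O(L^{-1})$. Hence $|S(y,y')|\le CL^{-\beta}$. \endofproof

\section{Averaging operators}

Here we prove Theorem 1.2. All foliation boxes are small enough that any two intersecting ones lie in a common chart.

Let $U_0\in L^2$ be constant on the plaques of a stable foliation box, and let $U=\chi U_0$, where $\chi$ is smooth and compactly supported in the box. Given $\phi\in C_c^\infty(\R^d)$, set
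$$\phi_h=h^{-d}\phi(\cdot/h),\qquad W=\phi_h*U,\qquad \mm(z)^2=h^{-d}\int_{B(z,Ch)}|U_0|^2\,dm .$$
We use $\mm$ only near the support of $\chi$, and we allow the constant in its definition to grow from one occurrence to the next. Clearly $|h^j\nabla^jW|\le C\mm$ and $\|\mm\|_{L^2}\le C\|U_0\|_{L^2}$.

\st{Lemma 5.1}{If $v\in E^s(z)$ and $|v|\le C\ell$, then $|W(z+v)-W(z)|\le h^{\theta/2}\mm(z)$ and $\mm(z)\le C\mm(z+v)$. For unit vectors $v\in E^s(z)$ we have $h|\partial_vW(z)|\le h^\ep\mm(z)$.}

\pf{Lemma 5.1} Slide every point along its stable plaque, changing its $y$-coordinate by that of $v$. This map preserves $U_0$ and has Jacobian $1+O(\ell^\theta)$ by (H2). On $B(z,Ch)$ it differs from the translation by $v$ by $O(\ell^{1+\theta})$. Changing variables in the integrals defining $W$ and $\mm$ gives the first two bounds. The third follows from the first, with $|v|=h^{1+\theta/4}$, and Taylor's formula. \endofproof

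\st{Proposition 5.2}{Assume $\int\phi=0$. Let $\zeta$ be a $\theta$-H\"older function compactly supported in an unstable foliation box, and set $F(\gamma)=\int_\gamma\zeta\,W\,dx$ for plaques $\gamma$ of this box. There is $\beta>0$ such that $\|F\|_{L^2(\mu)}\le h^\beta\|U_0\|_{L^2}$ for all small $h$.}

\pf{Proposition 5.2} {\bf Step 1.} Write $\phi$ as the divergence of a compactly supported smooth field. Then $W=h\sum\partial_iW_i$, where the $W_i$ have the same form as $W$. Split each $\partial_i$ along $E^s\oplus E^u\oplus E^c$. The stable parts contribute $O(h^\ep\int_\gamma\mm\,dx)$ to $F$, by Lemma 5.1. So do the unstable parts, as one sees by mollifying their H\"older coefficients at scale $h^{1/2}$ and integrating by parts along $\gamma$. These errors are $O(h^\ep\|U_0\|)$ in $L^2(\mu)$.

We may therefore replace $W$ by $h\,\partial_{e^c}W$, now with $\phi$ arbitrary. Take a smooth partition of unity $\{\zeta_X\}$ in the $x$-space, subordinate to a cover of bounded multiplicity by cubes $X$ of side $L^{-1}$. Set
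$$F_X(\gamma)=\int_\gamma\zeta_X\,\zeta\,h\,\partial_{e^c}W\,dx,\qquad H_X(\gamma)=\ell^{-d_s-1}\int_{\dist(z,\gamma|_X)\le C\ell}|U_0|^2\,dm .$$
By (H2), $\sum_X\int H_X\,d\mu\le C\|U_0\|^2$. By the Cauchy--Schwarz inequality it suffices to show that
\begin{equation}\label{goal}
\int|F_X|^2\,d\mu\le L^{-\beta}|X|\int H_X\,d\mu .
\end{equation}

\noindent{\bf Step 2.} Fix $\gamma$ and $X$, and consider the plaques $\gamma_{y,t}$ of Lemma 4.2. Mollify $E^s\oplus E^c$ along $\gamma$ at scale $h^{1/2}$. Parametrize $\gamma_{y,t}$ by its intersections with the resulting planes through the points $x\in\gamma$. This parametrization has Jacobian $1+O(h^\ep)$, and the point corresponding to $x$ has the form given in Lemma 4.2(a).

Let $g_x(t)$ be $W(x+tJ(x)e^c(x))$, multiplied by a smooth cut-off at scale $\ell$ which equals $1$ for $|t|\le2\ell$. We remove the stable displacement $z(x,y)-x$ by applying Lemma 5.1 to the first derivatives of $W$. This gives
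$$F_X(\gamma_{y,t})=\int_X\zeta_1(x)\,h\,g_x'\big(t+\Phi(x,y)\big)\,dx+O\big(h^\ep|X|^{1/2}H_X(\gamma)^{1/2}\big),$$
where $\zeta_1$ is bounded and independent of $(y,t)$. For the error we used that the integral of $\mm^2$ over $X$, along any of these plaques, is at most $C(\ell/h)^{d_s+1}H_X(\gamma)$.

By Lemma 4.3 and the trivial bound $\|T_\xi\|\le1$ we have $h^2\xi^2\|T_\xi\|^2\le L^{-\beta}(1+h^4\xi^4)$ for all real $\xi$. Apply Plancherel's theorem in $t$. The mean square of the main term over $y\in Y$ and $|t|\le\ell$ is at most
$$CL^{-\beta}\,\frac{|X|}{\ell}\int_X\int\big(|g_x|^2+|h^2g_x''|^2\big)\,dt\,dx\le CL^{-\beta}\,\frac{|X|}{\ell}\int_X\int_{|t|\le C\ell}\mm\big(x+tJe^c\big)^2\,dt\,dx .$$
By Lemma 5.1 we may also average $\mm^2$ over stable displacements of size $\ell$. Since $\ell^{1+\theta}$ is much smaller than $h$, Fubini's theorem then bounds the last expression by $CL^{-\beta}|X|H_X(\gamma)$. In view of Lemma 4.2(b),
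\begin{equation}\label{cell}
\int_{\cc(1)}|F_X|^2\,d\mu\le CL^{-\beta}|X|\,H_X(\gamma)\,\mu(\cc(1)).
\end{equation}

\noindent{\bf Step 3.} Fix $n$. Among the plaques with $n(\gamma,X)=n$ choose a maximal family $\{\gamma_i\}$ that is $1/C$-separated for $d_n$, with $C$ from Lemma 4.2(c). The corresponding sets $\cc_i(1)$ cover all plaques with this value of $n$. For a small constant $c$ the sets $\cc_i(c)$ are disjoint, and $\mu(\cc_i(1))\le C\mu(\cc_i(c))$. The plaques of $\cc_i(c)$ are $C\ell$-close to $\gamma_i$ over $X$. So on $\cc_i(c)$ the function $H_X$, with a larger constant in its definition, is at least $H_X(\gamma_i)$. Summing (\ref{cell}) over $i$ and over the $O(\log(1/h))$ values of $n$ gives (\ref{goal}) with a smaller $\beta$. \endofproof

\bigskip

Cover $M$ by finitely many unstable foliation boxes, with a subordinate smooth partition of unity $\{\chi_i\}$. In each box fix a smooth bump function $\zeta_i(x)\ge0$. Set
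$$\Pi_uV=\sum_i\chi_i\;\frac{\int_\gamma\zeta_iV\varrho\,dx}{\int_\gamma\zeta_i\varrho\,dx},\qquad\mbox{so that}\qquad \Pi_u^*V=\sum_i\zeta_i\;\frac{\int_\gamma\chi_iV\varrho\,dx}{\int_\gamma\zeta_i\varrho\,dx}.$$
Here $\gamma$ is the plaque of the $i$-th box through the given point. Define $\Pi_s$ in the same way. These operators are bounded on $L^2$, and $\Pi_u^*$ maps $C^1$ boundedly into a H\"older space.

\st{Proposition 5.3}{There is $\delta>0$ such that $\Pi_u^*\Pi_s$ is bounded from $H^{-\delta}$ to $H^\delta$.}

\pf{Proposition 5.3} Let $\|V\|_{L^2}=1$. Then $\Pi_sV$ is a finite sum of functions $U=\chi U_0$ as above. Take $\phi^0\in C_c^\infty$ with integral $1$. For every small $h$,
$$U=\phi^0_h*U+\sum_{j\ge0}\big(\phi^0_{2^{-j-1}h}-\phi^0_{2^{-j}h}\big)*U .$$
The image of the first term under $\Pi_u^*$ has H\"older norm $O(h^{-d})$. By Proposition 5.2 the image of the series has $L^2$ norm $O(h^\beta)$. Hence $\Pi_u^*\Pi_s$ maps $L^2$ boundedly to $H^{2\delta}$ for some $\delta>0$. Replacing $f$ by $f^{-1}$ gives the same for the adjoint $\Pi_s^*\Pi_u$. So $\Pi_u^*\Pi_s$ also maps $H^{-2\delta}$ to $L^2$, and the claim follows by interpolation. \endofproof

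\bigskip

\pf{Theorem 1.2} Let $c_n$ be the supremum of $|\la u\circ f^n,v\ra|$ over $u,v$ of mean zero in the unit ball of $H^\delta$. This ball is compact in $L^2$ and $f$ is mixing, so $c_n\to0$.

For such $u,v$ set $U=u\circ f^n$ and $V=v\circ f^{-k}$. Then $\|U\|_{H^{-\delta}}\le Cc_n$ and $\|V\|_{H^{-\delta}}\le Cc_k$. For $u\in C^1$ the oscillation of $u\circ f^n$ on stable plaques is at most $Ce^{-cn}\|u\|_{C^1}$. By mollification, $\|U-\Pi_sU\|_{L^2}\le Ce^{-cn}$ for our $u\in H^\delta$, with a smaller $c$. Similarly $\|V-\Pi_uV\|_{L^2}\le Ce^{-ck}$. Since $\la u\circ f^{n+k},v\ra=\la U,V\ra$, Proposition 5.3 gives
$$c_{n+k}\le Cc_nc_k+Ce^{-c\min\{n,k\}} .$$
Set $a_n=C\sup_{k\ge n}c_k+C'e^{-cn/2}$, where $C'^2\ge C^2+C'$. Then $a_{2n}\le a_n^2$, and $a_n$ decreases to $0$. Choose $n_0$ with $a_{n_0}\le1/2$. Then $a_{2^jn_0}\le2^{-2^j}$ for all $j$, which implies (\ref{mix}). \endofproof

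\section{Roughness is open and dense}

Fix $f\in\PH$. In this section $g\in\PH$ is close to $f$, and $K>2C_0$. The constants are uniform in $g$.

\st{Lemma 6.1}{Suppose that $g$ is $C^{K+3}$ close to $f$ and fails {\rm (R$_K$)}. Then there are a curve $\gamma$ on $[0,1]$ in an unstable plaque of $g$ and a vertical field $P\in E^s_g\oplus E^u_g$ along it, both with $W^{K,\infty}$ norm at most $C$, such that $|P|\ge c$ and $|\gamma(\tau)-\gamma(\tau')|\ge c|\tau-\tau'|$.}

\pf{Lemma 6.1} Restrict a counterexample to a short interval and normalize the section. Lemma 3.1 with large $N$ gives an iterate and an interval satisfying (\ref{reg}). The template vanishes, so $|w_j|\le C|v_j|$. Hence $\rho_I(P_j)$ controls all derivatives of $P_j$ up to order $K$. Divide by $\rho_I(P_j)$. Then restrict to a subinterval of fixed relative length near the point where the supremum in (\ref{reg}) is attained, and rescale it to $[0,1]$. \endofproof

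\bigskip

If $g_i\to f$ and all $g_i$ fail (R$_K$), then Lemma 6.1 and the Arzel\`a--Ascoli theorem show that $f$ fails (R$_K$). {\bf Thus (R) is an open condition.} For density we need points that do not come back near themselves.

\st{Lemma 6.2}{There are $\ell_1,c_1>0$ with the following property. For each $j\ge1$, every arc $\Gamma$ of diameter $\ell_1$ in an unstable plaque of $g$ contains $2^j$ points at mutual distances at least $e^{-Cj}$, each satisfying $d(g^iz,z)\ge c_1$ for all $i\ge1$.}

\pf{Lemma 6.2} Locally $g$ expands distances within unstable plaques by a factor $\lambda_u>1$. Choose $N_0$ with $\lambda_u^{N_0}\ge100N_0$. Then choose $\ell_1$ so small that arcs of diameter $\ell_1$ remain local for $N_0$ steps.

Suppose that $\Gamma'\subset\Gamma$ is an arc and $g^{jN_0}\Gamma'$ has diameter $\ell_1$ in a plaque. Let $jN_0<i\le(j+1)N_0$. If two points $z,z'\in\Gamma'$ both return at time $i$ to within $c_1$ of themselves, then
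$$d(g^iz,g^iz')\le2c_1+d(z,z')\le2c_1+\lambda_u^{-1}d(g^iz,g^iz').$$
So the images in $g^{jN_0}\Gamma'$ of all points that return at one of these times lie in $N_0$ sets of diameter $Cc_1$. For small $c_1$ the complement of these sets contains two arcs of diameter at least $\ell_1/(20N_0)$ at distance at least $c_1$ from each other. After $N_0$ steps each has diameter at least $\ell_1$. Trim them and repeat. The limit points of this binary construction give the required sets. \endofproof

\bigskip

\pf{Theorem 1.3} It remains to find, for a suitable $K$ and every large $R$, a map $g$ that satisfies (R$_K$) and is arbitrarily $C^R$ close to $f$.

Let $N$ be a large integer and $\eta=e^{-C_3N}$. Choose $C_3$ so that $N+1$ steps of $g$ multiply distances by at most $\eta^{-1/6}$. Set $k=\lceil3/\theta\rceil$ and $N'=C_4N$. Here $C_4$ is so large that the derivatives along an orbit segment of length $N'-1$ determine $E^s_g$ at its initial point up to $\eta$. This is possible by contraction of cones. The number $K$ is fixed in Step 2, independently of $R$. Take $R\ge K+d+3$ and set
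$$\varsigma=\eta^{1/10},\qquad r=\varsigma^{1/(R+2)} .$$

\noindent{\bf Step 1. The perturbation.} Cover $M$ by $O(r^{-d})$ coordinate cubes $Z$ of side $r$, in such a way that their middle halves still cover $M$. Arrange them in boundedly many layers, so that the doubles of the cubes in one layer are disjoint. For each $Z$ choose independently a polynomial $\phi_Z(x,y)$ of degree at most $k$. Its coefficients, in coordinates centered in $Z$, are independent and uniform in $[-\varsigma,\varsigma]$.

Let $\Xi$ be a primitive of $\phi_Z$ in $x_1$, multiplied by a cut-off that equals $1$ on $Z$ and is supported in $2Z$. The field $(\partial_{x_1}\Xi)\partial_t-(\partial_t\Xi)\partial_{x_1}$ is divergence free and has $C^R$ norm $O(\varsigma r^{-R-1})=O(r)$. Its time-one map $h_Z$ moves points by $O(\varsigma)$. Near the middle half of $Z$ it is the shear
$$(x,y,t)\longmapsto(x,y,t+\phi_Z(x,y)).$$
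Let $g$ be obtained by applying all the $h_Z$, layer by layer, and then $f$. Then $g\in\PH$, and $g\to f$ in $C^R$ as $N\to\infty$. We show that the (outer) probability that $g$ fails (R$_K$) tends to zero.

\medskip
\noindent{\bf Step 2. Polynomial data.} Suppose $g$ fails (R$_K$), and take $\gamma,P$ from Lemma 6.1. Choose an interval $I$ such that $\Gamma=g^N\gamma(I)$ has diameter $\ell_1$ in a plaque. Then $|I|\le Ce^{-cN}$. Along $\gamma$ consider the $(d_u+1)$-planes $\Sigma=E^u_g+\R P$. Each of them meets $E^s_g$ in a line, and so do all their images.

Record a point of $I$ and the Taylor polynomials there, of degree less than $K$, of $\gamma$, of $P$ and of the plaque. Round everything to precision $e^{-cKN}$. We call this record the {\it data}. There are at most $e^{C_KN}$ possible data. For parameters within $Ce^{-cN}$ of the recorded one, the data determine the point of $\gamma$, the plane $\Sigma$ and the $k$-jet of the plaque, up to $Ce^{-c(K-k)N}$. During $N+1$ steps these errors grow by at most $e^{C_kN}$. {\bf Fix $K$ so that they stay below $\eta^{1/\theta}$.} Then fix an integer $n_0$ with $3C_3n_0/10>C_K$.

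\medskip
\noindent{\bf Step 3. Test points.} We claim that for large $N$ there are points $z_1,\dots,z_{n_0}\in\Gamma$, at mutual distances at least $Cr$, with
\begin{equation}\label{avoid}
d(g^jz_i,z_{i'})\ge Cr\qquad\mbox{for all }i,i'\mbox{ and }-N\le j\le N',\ j\ne0 .
\end{equation}
The points given by Lemma 6.2 satisfy this for $i=i'$ and $j>0$. They also do so for $i=i'$ and $-c\log(1/r)\le j<0$, as one sees by applying $g^{-j}$. For the remaining negative $j$ the set $g^j\Gamma$ has diameter at most $r^{c'}$, with $0<c'<1/2$. Take the points of Lemma 6.2 to be $3r^{c'}$-separated. There are at least $r^{-c''}$ of them, and each remaining $j$ excludes at most one. The orbit segment of each point passes near at most $N+N'$ of the other points. Since $r^{-c''}$ is exponentially large in $N$, we can select $n_0$ points with no such visits among them. This proves the claim.

Write $z_i=g^N\gamma(\tau_i)$, and round $\tau_i$ to a point $\bar\tau_i$ of a fixed $\eta^{1/2}$-net. Choose a cube $Z_i$ whose middle half contains $z_i$. Let $l_i$ be the index of a largest $y$-component of a vector spanning the intersection of $E^s_g(z_i)$ with the image of $\Sigma$. Together with the data, the numbers $\bar\tau_i,l_i$ and the cubes $Z_i$ have at most
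\begin{equation}\label{count}
e^{C_KN}\big(C\eta^{-1/2}r^{-d}\big)^{n_0}
\end{equation}
possible values.

\medskip
\noindent{\bf Step 4. The probability of one choice.} Fix these values, and condition on all $\phi_Z$ other than $\phi_{Z_1},\dots,\phi_{Z_{n_0}}$. By (\ref{avoid}), the orbit of $z_i$ from time $-N$ to time $N'$ meets the supports of the unconditioned shears only once, when $h_{Z_i}$ is applied at time $0$. So the data and the conditioned polynomials determine, up to $\eta^{1/\theta}$, the $k$-jet of the plaque just before $h_{Z_i}$ is applied, at the point with parameter $\bar\tau_i$. Let $y_{l_i}=\pi_i(x)$ be the corresponding Taylor polynomial, and set
$$\phi_i^*(x,y)=y_{l_i}-\pi_i(x).$$
This polynomial has bounded coefficients. At the same moment the test point lies on the plaque within $C\eta^{1/3}$ of the point with parameter $\bar\tau_i$. Hence $\phi_i^*=O(\eta^{1/\theta})$ at the test point.

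Suppose that two maps $g$ and $\tilde g$ both produce our fixed values, and that $\tilde\phi_{Z_i}=\phi_{Z_i}+s_i\phi_i^*$ for all $i$. We claim that $|s_i|\le C\eta$. Follow the point with parameter $\tau_i$ on each of the two curves, where $\tau_i$ is the test parameter for $g$. Just before the shear in $Z_i$, the two points and the two planes $\Sigma$ agree up to $C\eta^{1/\theta}$. Just after it the points still agree up to $C\eta^{1/\theta}$, by the bound on $\phi_i^*$. By (\ref{avoid}), the choice of $N'$ and (H1), the two stable spaces at this moment agree up to $C\eta$.

Write the plane for $g$ at this moment as $E^u\oplus\R v$, with a unit vector $v\in E^s$. Up to $C\eta$, the plane for $\tilde g$ is its image under $u\mapsto u+s_i\,d\phi_i^*(u)\,\partial_t$. The determinant of that image together with $E^s$ equals
$$s_i\;d\phi_i^*(v)\;\det(E^u,\partial_t,E^s).$$
This is $O(\eta)$, because the plane for $\tilde g$ meets the stable space of $\tilde g$. The last two factors are bounded away from zero, by the choice of $l_i$ and of the charts. This proves the claim.

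The coefficient of $y_{l_i}$ in $\phi_i^*$ is $1$. By Fubini's theorem, the conditional probability of our fixed values is therefore at most $(C\eta/\varsigma)^{n_0}$. Multiply by (\ref{count}) and use $r^{-d}\le\varsigma^{-1}$. The probability that $g$ fails (R$_K$) is at most $e^{C_KN}(C\eta^{3/10})^{n_0}$, which tends to zero by the choice of $n_0$. \endofproof

\end{document}
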